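\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\B}{\beta}
\newcommand{\CM}{\mathfrak{M}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\MW}{\mathcal{W}}
\newcommand{\MU}{\mathcal{U}}
\newcommand{\MP}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title[Local moves for three sheets]{Local moves between branched coverings of $S^3$:\\ the case of three sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 57M12; Secondary 57K10, 20N05}
\keywords{branched covering, covering move, colored braid, colored link, Moufang loop}

\begin{abstract}
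We give a single local move, on six strands, that relates any two presentations of a closed oriented $3$-manifold as a simple $3$-sheeted branched covering of $S^3$, without adding a sheet. The number six is optimal: no finite set of local moves on fewer strands suffices. We also show that every closed oriented $3$-manifold, $S^3$ included, has infinitely many $3$-sheeted presentations no two of which are related by Montesinos moves, and that for $2$-sheeted coverings no finite set of local moves suffices.
\end{abstract}

\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

By a theorem of Hilden and Montesinos (\cite{H}, \cite{M1}), every closed oriented $3$-manifold is a simple $3$-sheeted covering of $S^3$ branched over a link. It can therefore be described by a link diagram whose arcs are colored by transpositions. The description is far from unique, and the problem of covering moves, which goes back to Montesinos, asks:

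\begin{center}
\textit{In a given degree, is there a finite set of local moves that relates\\ any two colored links representing the same $3$-manifold?}
\end{center}

Montesinos proposed two moves on two strands. Move $\MM$ removes three half twists between strands whose colors are distinct and do not commute. Move $\MP$ changes a crossing between strands whose colors are disjoint. In degree $3$ only $\MM$ is available. He proved that it does not suffice for the connected sum of four copies of $S^1\times S^2$, and left the case of $S^3$ open \cite{M2}.

Piergallini found a complete set of moves in degree $3$ by adding three non-local moves \cite{P1}. He then showed that $\MM$ and $\MP$ suffice once a fourth sheet is added \cite{P2}. Apostolakis did the same for degree $4$, with a fifth sheet (\cite{A1}, \cite{A2}). Bobtcheva and Piergallini (\cite{BP1}, \cite{BP2}) proved that $\MM$ and $\MP$ relate any two coverings by the same manifold after both are stabilized to a common degree $d\geq4$; Mukherjea \cite{Mu} has given another proof. As far as we know, every calculus for degree $3$ so far either uses non-local moves or leaves degree $3$.

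We settle the problem in the two remaining degrees. Let $\MW$ be the move that deletes the braid
$$(\B_0\B_1\B_2\B_3\B_4)^{18}(\B_1\B_2\B_3\B_4)^{-10}$$
from six strands colored $(12),(23),(23),(23),(23),(23)$. In other words, three full twists on all six strands may be traded for two full twists on the last five.

Theorem~\ref{main} shows that $\MM$ and $\MW$ relate any two tricolored links representing the same manifold. Corollary~\ref{single} combines them into one move on six strands.

Theorem~\ref{six} shows that this is sharp: no finite set of local moves on at most five strands suffices in degree $3$.

Theorem~\ref{alone} shows that $\MM$ alone fails for every manifold, leaving infinitely many classes. For $S^3$ this answers the question of Montesinos in the negative.

Theorem~\ref{two} shows that no finite set of local moves suffices in degree $2$. Thus a finite local calculus exists in degree $d\geq2$ exactly when $d\geq3$.

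The proof of Theorem~\ref{main} follows the Heegaard splitting strategy of \cite{P1} and \cite{A1}. Its main input is the description by Birman and Wajnryb \cite{BW1} of the braids that lift to the identity, and $\MW$ is a simplified form of their relator. The new point is to work throughout with Heegaard surfaces that have one boundary component, so that the non-local relations never arise. Theorem~\ref{six} uses a secondary form of the cup length obstruction of Berstein and Edmonds \cite{BE1}. Theorem~\ref{alone} uses colorings by a non-associative Moufang loop. The reflections behind these colorings are known from the theory of triality (\cite{D}, \cite{HN}), and non-abelian colorings were used against $3$-moves in \cite{DP}.

The paper is organized as follows. Section~\ref{prelim} fixes the definitions and introduces the moves. Section~\ref{disc} treats coverings of the disc. Section~\ref{sphere} proves that the moves suffice. Section~\ref{negative} contains the three negative results, and Section~\ref{questions} lists some questions. Two appendices collect the background on Moufang loops and on PL forms.

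\section{Preliminaries}\label{prelim}

We work in the PL category. Closed $3$-manifolds are connected and oriented, homeomorphisms preserve orientation, and coverings are branched and simple. We write $\CM(\Sigma)$ for the mapping class group of a surface relative to its boundary, and use the standard facts about it found in \cite{FM}.

\subsection{Local moves}
A \emph{$d$-colored} link or tangle $T$ carries a homomorphism from the group of its complement to the symmetric group $\mathcal S_d$ that sends meridians to transpositions. It determines a $d$-sheeted covering with total space $E(T)$. Tangles may have closed components, and their coverings may be disconnected. For a link $L\subset S^3$ we require $E(L)$ to be connected, and we disregard the numbering of the sheets. \emph{Tricolored} means $3$-colored.

\begin{defn}
A \emph{local move on $k$ strands} is a pair of colored tangles $T,T'$ in a ball $B$, with the same $2k$ endpoints and the same covering over $\partial B$, such that the identity of that covering extends to a homeomorphism $E(T)\to E(T')$. To apply the move is to replace a copy of $T$ in a link by $T'$, or conversely, with any numbering of the sheets.

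A set of local moves is \emph{complete in degree $d$} if any two $d$-colored links representing the same manifold are related by these moves and colored isotopy.
\end{defn}

A local move clearly preserves the represented manifold.

\subsection{Branched coverings over $D^2$}\label{words}
Until Subsection~\ref{twosheets} the degree is $3$. Put
$$a=(12),\qquad b=(23),\qquad c=(13).$$
A covering of the disc $D$ with branch values $A_0,\dots,A_{n-1}$ is given by a \emph{word} $\rho$, the sequence of monodromies of the standard lassos at a base point in $\partial D$. Braids and tangles are composed from left to right and drawn from top to bottom. The generator $\B_i$ changes the colors $(x,y)$ in positions $i,i+1$ to $(xyx,x)$. A braid that returns a word to itself is \emph{liftable}.

A word is \emph{admissible} if its product is the $3$-cycle $ab$. It then has even length $2g+2$. Its total space $\Sigma(\rho)$ has genus $g$ and one boundary component, and the boundaries of all these surfaces are canonically identified. Any two admissible words of the same length are joined by a colored braid (\cite{BE2}, \cite{MP}). The standard one is
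$$\rho_g=(a,b,\dots,b),\qquad\text{with $2g+1$ entries $b$}.$$
A colored braid $\B$ from $\rho$ to $\rho'$ lifts to an isotopy class of homeomorphisms $\lambda(\B):\Sigma(\rho)\to\Sigma(\rho')$ that are the identity on the boundary.

A \emph{pair} consists of two adjacent strands of the same color. Moving a pair as a unit never changes the colors of the other strands. The pair keeps its own color when it passes over a strand, and is conjugated when it passes under one.

\subsection{The moves}
Let $F_k$ be the full twist on the strands $0,\dots,k$ and $G_k$ the full twist on the strands $1,\dots,k$:
$$F_k=(\B_0\cdots\B_{k-1})^{k+1},\qquad G_k=(\B_1\cdots\B_{k-1})^{k}.$$

\begin{defn}
Put $W=F_5^3G_5^{-2}$. Each of the following moves replaces the indicated colored braid by the trivial one:
$$\MM:\ \B_0^3\text{ on }\rho_0,\qquad \MW:\ W\text{ on }\rho_2,\qquad \MU:\ \B_0^{-3}W\text{ on }\rho_2 .$$
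\end{defn}

\begin{lem}\label{local}
$\MM$, $\MW$ and $\MU$ are local moves.
\end{lem}
\begin{proof}
It is enough to show that $\B_0^3$ and $W$ lift to the identity. The first is clear, since $\Sigma(\rho_0)$ is a disc.

Let $S=\Sigma(\rho_2)$, and let $D'\subset D$ be the standard disc around $A_1,\dots,A_5$. Over $D'$ lie a disc, in sheet $1$, and a genus $2$ surface $S'$ with connected boundary. The complement of $S'$ in $S$ is an annulus. Now $F_5^3$ lifts to the Dehn twist about $\partial S$. The braid $G_5^2$ lifts to the Dehn twist about $\partial S'$, together with twists about an inessential curve. Hence $\lambda(W)=1$.
\end{proof}

We write $\equiv$ for the equivalence of colored braids generated by $\MM$. Thus $\B_i^3\equiv1$ whenever the colors in positions $i,i+1$ differ. We write $\sim$ for the equivalence of colored tangles generated by $\MM$, $\MW$ and isotopy.

\section{Three sheets I: Coverings over $D^2$}\label{disc}

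\subsection{The lifting homomorphism}
Set
\begin{align*}
J_k&=F_kG_k^{-1}=\B_0\B_1\cdots\B_{k-1}^2\cdots\B_1\B_0,\\
V_k&=G_{k+1}G_k^{-1}=\B_k\cdots\B_2\B_1^2\B_2\cdots\B_k .
\end{align*}
Both commute with $G_k$. Set also
$$\delta=w^{-1}\B_3w,\qquad\text{where}\quad w=\B_2\B_1\B_0^2\B_1\B_2^2\B_1\B_0=\B_2\B_1\B_0J_3 .$$

We use the following result for surfaces with one boundary component. It is contained in Theorems 3.1 and 5.1 of \cite{BW1}; see also the errata \cite{BW2}. Our indices are those of \cite{BW1} lowered by one.

\begin{thm}[\bf Birman--Wajnryb]\label{bw}
The group of liftable braids of $\rho_g$ is generated by $\B_0^3,\B_1,\dots,\B_{2g}$ and, if $g\geq2$, by $\delta$. The homomorphism $\lambda$ maps it onto $\CM(\Sigma(\rho_g))$. The kernel is the normal closure of $\B_0^3$ and, if $g\geq2$, of
$$R=G_4\,V_4\delta^{-1}V_4^{-1}\,\delta^{-1}.$$
\end{thm}

The relator $R$ expresses the chain relation, and is called $B'$ in \cite{BW1}. For $g\leq1$ the last assertion follows from the first, because the mapping class group of a one-holed torus is the braid group on three strands.

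\subsection{The kernel}
We now show that $R$ and $W$ give the same move modulo $\MM$.

\begin{lem}\label{cable}
The following hold for braids colored at the top by $(a,b,\dots,b)$.
\begin{itemize}
\item[(a)] $J_2^2\equiv\B_1^{-1}$.
\item[(b)] $F_{k+1}^3\equiv G_k^3(J_k^2V_k)^2$ for even $k\geq2$.
\item[(c)] $J_3^3G_3\equiv1$.
\item[(d)] $\delta\equiv G_4J_4^2$.
\end{itemize}
\end{lem}
\begin{proof}
(a) The braid $J_2=\B_0\B_1^2\B_0$ takes $(a,b,b)$ to $(a,c,c)$. On both words its factor $\B_1^2$ acts on distinct colors. So
$$J_2^2\equiv\B_0\B_1^{-1}\B_0^2\B_1^{-1}\B_0 .$$
The middle factor $\B_0^2$ acts on $(c,b,c)$ and may be replaced by $\B_0^{-1}$. The braid relation then gives $\B_1^{-1}$.

For the other parts, regard the strands $1,\dots,k$ as one cable. Conjugating by $m=\B_{k-1}\cdots\B_0$ puts the cable at the left of two single strands. Let $t$ be the cabled braid in which the first single strand encircles the cable, let $s$ be the half twist of the two single strands, and let $G$ be the full twist inside the cable. Then $G$ and $Z=tsts=stst$ commute with $s$ and $t$. The relations of the braid group on three strands give
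$$mJ_km^{-1}=t,\qquad mV_km^{-1}=s^{-1}ts,\qquad mG_km^{-1}=G,\qquad mF_{k+1}m^{-1}=GZ.$$

(b) For even $k$ the cable has trivial total monodromy. The colors of the two single strands therefore always have product $ab$. They are distinct, so $s^3\equiv1$ at every stage. Hence
$$t^2s^{-1}ts\equiv t^2s(sts)=t^2st^{-1}Z .$$
The square of the right side is $t^2(sts)t^{-1}Z^2=Z^3$, which proves (b).

(c) By (b) and (a), $F_3^3\equiv\B_1^6(\B_1^{-1}V_2)^2=G_3^2$. Since $F_3=J_3G_3$, this is (c).

(d) Take $k=3$. Then
$$m\delta m^{-1}=t^{-1}st=t^{-2}s^{-1}Z.$$
Since $G_4J_4^2=F_4^2G_4^{-1}$ and $G_4=G_3V_3$, we also have
$$mG_4J_4^2m^{-1}=GZ^2s^{-1}t^{-1}s=Gts^2Z .$$
Both braids start with the cable colored $b$ and the single strands colored $c,b$. By (c), $t^{-2}\equiv Gt$ on these colors. After this factor the single strands are colored $a,b$, so $s^{-1}\equiv s^2$.
\end{proof}

\begin{prop}\label{WR}
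$W\equiv R^{-1}$.
\end{prop}
\begin{proof}
By Lemma~\ref{cable}(d), $\delta$ commutes with $G_4$ modulo $\MM$. Parts (b) and (d) give $F_5^3\equiv G_4(\delta V_4)^2$. Since $G_5^2=G_4^2V_4^2$, we obtain $W\equiv\delta V_4\delta V_4^{-1}G_4^{-1}=R^{-1}$.
\end{proof}

\begin{cor}\label{lifting}
Let $\rho,\rho'$ be admissible words of the same length. Every homeomorphism $\Sigma(\rho)\to\Sigma(\rho')$ that is the identity on the boundary is the lift of a colored braid, and this braid is unique up to $\sim$.
\end{cor}
\begin{proof}
Join $\rho$ and $\rho'$ to $\rho_g$ by colored braids, and apply Theorem~\ref{bw} and Proposition~\ref{WR}.
\end{proof}

\section{Three sheets II: Coverings over $S^3$}\label{sphere}

\subsection{Handlebodies}
In this section tangles lie in $D\times I$ and run between admissible words. Let $\rho$ have length $2g+2$. A \emph{filling} of $\Sigma(\rho)$ is a handlebody whose boundary is $\Sigma(\rho)$ capped with a disc. Up to homeomorphism relative to the boundary, a filling is determined by its \emph{meridians}, the curves in $\Sigma(\rho)$ that bound discs in it.

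A \emph{lower tangle} on $\rho$ is a tangle from $\rho$ to $\rho_0$ without local maxima. Each minimum lifts to a $2$-handle, so the covering of a lower tangle is a filling of $\Sigma(\rho)$.

Let $e$ be the tangle from $(a,a,\rho_{g-1})$ to $\rho_{g-1}$ that joins the first two strands by a cup. Its $2$-handle is attached along the non-separating curve $\gamma_0$ that lies over the interval $A_0A_1$. A \emph{compression along} a non-separating curve $\gamma\subset\Sigma(\rho)$ is a tangle $\B e$, where $\B$ is a braid whose lift takes $\gamma$ to $\gamma_0$. Compressions exist by Corollary~\ref{lifting}.

Any tangle with one minimum and no maximum is isotopic to a compression followed by a braid. Indeed, the pair above the minimum can be moved to the left and given the color $a$ by passing it around the other strands. The other strands can then be braided into $\rho_{g-1}$.

\begin{lem}\label{stab}
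If $\B e$ and $\B'e$ are compressions along the same curve, then $\B'e\sim\B e\eta$ for some braid $\eta$.
\end{lem}
\begin{proof}
Let $\Gamma$ be the group of liftable braids of $(a,a,\rho_{g-1})$ in which the first two strands stay together as a cable, possibly twisted. For $\kappa\in\Gamma$ the tangle $\kappa e$ is isotopic to $e\bar\kappa$, where $\bar\kappa$ is obtained by deleting the cable. By Corollary~\ref{lifting} it therefore suffices to show that $\lambda(\Gamma)$ is the whole stabilizer of $\gamma_0$.

Put $\Sigma'=\Sigma(\rho_{g-1})$. Shrink the cable to a point $u$ next to the base point, and let $z_1,z_2\in\Sigma'$ be its lifts in sheets $1$ and $2$. The stabilizer of $\gamma_0$, modulo the Dehn twist $\lambda(\B_0)$ about $\gamma_0$, is the mapping class group of $(\Sigma',\{z_1,z_2\})$. By the Birman exact sequence, this is an extension of $\CM(\Sigma')$ by the two-string braid group of $\Sigma'$. The liftable braids on the other strands map onto $\CM(\Sigma')$. It remains to realize the two-string braid group.

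Carrying $u$ around a loop whose monodromy preserves $\{1,2\}$ gives an element of $\Gamma$. It moves $z_1$ and $z_2$ along the lifts of the loop. Let $D'$ be a regular neighborhood of the standard paths from $u$ to the branch values colored $b$. Over $D'$ the point $z_1$ lies in a disc, and $z_2$ lies in a surface $S'$ whose complement in $\Sigma'$ is an annulus. A generic loop in $S'$ based at $z_2$ projects to a loop whose lift at $z_1$ stays in the disc. So we obtain the push of $z_2$ along every loop in $S'$.

The lasso around the branch value colored $a$ gives a half twist $\xi$ exchanging $z_1$ and $z_2$, along an arc that meets $S'$ only in an end segment. The group $\pi_1(\Sigma'\setminus z_1,z_2)$ is generated by $\pi_1(S',z_2)$ and the lasso around $z_1$ along this arc, whose push is $\xi^{\pm2}$. Thus we obtain all pushes of $z_2$, and by conjugating with $\xi$ all pushes of $z_1$. Together with $\xi$ they generate the two-string braid group.
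\end{proof}

\begin{prop}\label{filling}
Every filling $H$ of $\Sigma(\rho)$ is the covering of a lower tangle on $\rho$, and this tangle is unique up to $\sim$.
\end{prop}
\begin{proof}
We use induction on $g$. The case $g=0$ is contained in Corollary~\ref{lifting}.

Let $g>0$ and let $\gamma$ be a non-separating meridian of $H$. Choose a compression along $\gamma$. Cutting $H$ along the disc bounded by $\gamma$ gives a filling of $\Sigma(\rho_{g-1})$. Follow the compression by a lower tangle for that filling. The result is a lower tangle with covering $H$. By Lemma~\ref{stab} and the induction hypothesis, its class $T(\gamma)$ under $\sim$ depends only on $H$ and $\gamma$. Every lower tangle with covering $H$ lies in some $T(\gamma)$, so we must show that $T(\gamma)$ is independent of $\gamma$.

If $g=1$ there is only one such $\gamma$ up to isotopy. Let $g\geq2$, and suppose first that $\gamma$ and $\gamma'$ are distinct members of one complete system of meridians. By Corollary~\ref{lifting} there is a braid from $\rho$ to $(a,a,a,a,\rho_{g-2})$ whose lift takes them to the curves over $A_0A_1$ and $A_2A_3$. Follow it by cups on these two pairs, and then by a lower tangle for the remaining filling. Either cup can be placed above the other, so this tangle lies in both $T(\gamma)$ and $T(\gamma')$.

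For arbitrary $\gamma,\gamma'$, extend $\gamma$ to a complete system of discs with boundaries in $\Sigma(\rho)$. Surgery along an outermost arc on the disc bounded by $\gamma'$ replaces one disc of the system and lowers the number of intersections. Repeat until there are no intersections. In the ball obtained by cutting along the system, the disc of $\gamma'$ then separates the two copies of some disc, because $\gamma'$ is non-separating. It can be substituted for that disc. Since $g\geq2$, consecutive systems in this process share a disc. Hence $T(\gamma)=T(\gamma')$.
\end{proof}

\subsection{Moves}\label{moves}
The \emph{closure} of a tangle from $\rho_0$ to $\rho_0$ is its union with the trivial such tangle along the boundary sphere. Every tricolored link is a closure. To see this, take a path joining two points of the link along which their monodromies differ, and remove a ball neighborhood of the path.

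Moving all maxima above all minima, we can write the tangle as $\overline{T_1}T_2$. Here $T_1,T_2$ are lower tangles on the same admissible word $\rho$, and the bar denotes reflection in a horizontal plane. The two fillings form a Heegaard splitting of the represented manifold. The Heegaard surface is $\Sigma(\rho)$, capped with a disc that lies over the closing ball.

\begin{thm}\label{main}
Two tricolored links represent the same $3$-manifold if and only if they are related by colored isotopy and a finite sequence of moves $\MM$ and $\MW$.
\end{thm}
\begin{proof}
One direction is Lemma~\ref{local}. For the other, write the links as closures of $\overline{T_1}T_2$ and $\overline{T_1'}T_2'$, with middle words $\rho$ and $\rho'$.

A strand that crosses the middle level can be isotoped to a zigzag that crosses it three times. This stabilizes the Heegaard splitting, as in \cite{P1}: it adds a handle on which the two new meridians meet once. By the Reidemeister--Singer theorem we may therefore assume that some homeomorphism of the two manifolds carries upper handlebody to upper handlebody and lower to lower. After an isotopy, it restricts to the canonical identification on the capping discs.

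We obtain a homeomorphism $\Sigma(\rho)\to\Sigma(\rho')$ that is the identity on the boundary and takes the meridians of $T_i$ to those of $T_i'$, for $i=1,2$. By Corollary~\ref{lifting} it is the lift of a braid $\B$. Proposition~\ref{filling} gives $T_i\sim\B T_i'$. Reflection inverts braids, so it preserves $\sim$. Therefore
$$\overline{T_1}T_2\sim\overline{T_1'}\B^{-1}\B T_2'=\overline{T_1'}T_2'.\qedhere$$
\end{proof}

\begin{cor}\label{single}
The single move $\MU$ is complete in degree $3$.
\end{cor}
\begin{proof}
Let $C$ be the tangle from $\rho_0$ to $\rho_2$ with caps on the strands $2,3$ and $4,5$. Let $C'$ be the tangle from $\rho_2$ to $\rho_0$ with cups on the strands $1,2$ and $3,4$. Then $CC'$ is trivial. Full twists slide off the caps, so $CF_5=\B_0^2C$ and $CG_5=C$. Also $\B_0$ commutes with the caps. Hence
$$C\B_0^{-3}WC'=\B_0^3 .$$
Thus $\MU$ implies $\MM$, and then it implies $\MW$.
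\end{proof}

\section{Moves that do not suffice}\label{negative}

\subsection{The move $\MM$ alone}
Fix a finite simple non-associative Moufang loop $Q$ (see Appendix~\ref{loops}). Let $K$ consist of the symbols $x_a,x_b,x_c$ with $x\in Q$. We call the subscript the color of the symbol.

A \emph{line} is a triple $\{x_a,y_b,z_c\}$ with $(xy)z=1$. This condition is invariant under cyclic permutations, and two symbols of different colors lie on a unique line. For $p=x_a$ define an involution $r_p$ of $K$ by
$$u_a\mapsto(xu^{-1}x)_a,\qquad v_b\mapsto((xv)^{-1})_c,\qquad w_c\mapsto((wx)^{-1})_b .$$
For the other colors define $r_p$ by permuting $a,b,c$ cyclically. If $p$ and $q$ have different colors, then $r_p(q)$ is the third point of their line.

The involution $r_p$ preserves lines. Indeed, if $vw=u^{-1}$, the Moufang identity gives $(xv)(wx)=xu^{-1}x$. It follows that $r_{r_p(q)}=r_pr_qr_p$, since both sides preserve lines and they agree on two of the three colors. Also $r_p(p)=p$. So $K$ is an involutory quandle.

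A \emph{$K$-coloring} of a tricolored diagram assigns to each arc a symbol of the same color, so that at each crossing the two under arcs are exchanged by the involution of the over arc. The number of $K$-colorings is invariant under colored isotopy. It is invariant under renumbering of the sheets, since the $r_p$ induce all transpositions of the colors. It is also invariant under $\MM$, because the three points of a line act on one another exactly as $a,b,c$ do.

What was said about pairs in Subsection~\ref{words} holds as well for two adjacent strands with the same symbol.

\begin{lem}\label{recolor}
Consider a $K$-coloring of an admissible word, containing a pair $U$ of color $b$. Suppose that outside $U$ it contains single entries $1_a$ and $1_b$, and two pairs $(y_b,y_b)$ for each $y\in Q$. Then for every $x\in Q$ there is a liftable braid $\kappa$ with $\lambda(\kappa)=1$ that changes the entries of $U$ to $x_b$ and changes no other entry.
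\end{lem}
\begin{proof}
Choose $y,z\in Q$ such that left multiplication by $y$ does not commute with right multiplication by $z$. The conclusion is unaffected by rearranging the word with a colored braid, provided that $U$ keeps its entries and does not influence the others. We move $U$ to the left, over the other strands, and pass four other pairs around the strands $1_a$ and $1_b$. In this way we may assume that the word begins
$$U,\ 1_a,1_a,\ y_a,y_a,\ 1_c,1_c,\ z_c,z_c .$$
The involutions of the entries outside $U$ generate a group containing every $r_p$. This was true before the rearrangement, which does not change that group.

Let $\Pi$ be the group of those loops, based at $U$ in the complement of the other branch values, whose monodromy commutes with $b$. Carrying $U$ along them gives a homomorphism from $\Pi$ to the liftable braids. These braids change only the entries of $U$, so $\Pi$ acts on the symbols of color $b$, that is, on $Q$. For every $v\in Q$ we have
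\begin{equation}\label{transl}
r_{v_a}r_{1_a}(x_b)=(v^{-1}x)_b,\qquad r_{v_c}r_{1_c}(x_b)=(xv^{-1})_b .
\end{equation}
Thus $\Pi$ realizes all left and right multiplications, and it acts primitively because $Q$ is simple. The loops whose braids lift to the identity form a normal subgroup $N$ of $\Pi$. Hence $N$ acts either transitively or trivially, and it remains to exclude the second case.

Let $\ell_1$ be the standard simple loop around the adjacent entries $1_a,y_a$, and $\ell_2$ the one around the adjacent entries $1_c,z_c$. These loops belong to $\Pi$ and meet only at $U$. By \eqref{transl} and the choice of $y,z$, their actions on $Q$ do not commute.

On the other hand, their lifts do commute. The covering surface is obtained from the covering with $U$ deleted by attaching a tube, whose feet lie over $U$ in sheets $2$ and $3$. Carrying $U$ along a loop slides the feet along the lifts of that loop. Sheet $3$ is unbranched over the disc bounded by $\ell_1$, so the foot in sheet $3$ merely goes around a disc. Up to twisting the tube, $\ell_1$ therefore gives the slide of the foot in sheet $2$ along a lift of $\ell_1$. In the same way $\ell_2$ gives the slide of the foot in sheet $3$ along a lift of $\ell_2$. These two lifted loops are disjoint, so the slides commute. Thus the commutator of $\ell_1$ and $\ell_2$ lies in $N$ and acts non-trivially.
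\end{proof}

\begin{thm}\label{alone}
Every closed oriented $3$-manifold is represented by infinitely many tricolored links, no two of which are related by colored isotopy and moves $\MM$.
\end{thm}
\begin{proof}
Put $r=2|Q|$. Let $P$ be a sequence of $r$ pairs, two of them equal to $(y_b,y_b)$ for each $y\in Q$. Let $O$ be the sequence of $2r$ entries $1_b$. Then
$$w_1=(1_a,O,1_b,P),\qquad w_2=(1_a,P,1_b,O)$$
are $K$-colorings of $\rho_{2r}$. Applying Lemma~\ref{recolor} to one pair at a time, we pass from $w_1$ to $(1_a,P,1_b,P)$ and then to $w_2$. So there is a liftable braid $\kappa$ with $\lambda(\kappa)=1$ that takes $w_1$ to $w_2$.

Let $C$ have caps on the strands $(2,3),\dots,(4r,4r+1)$, and let $C'$ have cups on the strands $(1,2),\dots,(4r-1,4r)$. Then $CC'$ is the trivial tangle from $\rho_0$ to $\rho_0$. Since $\lambda(\kappa)=1$, the tangle $T_0=C\kappa C'$ has the same total space relative to the boundary.

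Now $w_1$ extends over $C$ and $w_2$ extends over $C'$. This gives a $K$-coloring of $T_0$ with $(1_a,1_b)$ at both ends. It differs from the coloring by the line $\{1_a,1_b,1_c\}$, which exists on every tricolored tangle.

Represent the given manifold by the closure of a tangle $T$. The closure of $TT_0^n$ represents the same manifold and has at least $2^n$ $K$-colorings. So the number of $K$-colorings takes infinitely many values on these links.
\end{proof}

\subsection{An invariant of $3$-sheeted coverings}
Let $p:M\to S^3$ be a $3$-sheeted covering. Cohomology has real coefficients unless stated otherwise. We use PL forms, the trace $p_*$ and the linking number $\lk$ as in Appendix~\ref{forms}, and omit wedge signs.

Call a form $\alpha$ on $M$ \emph{balanced} if $p_*\alpha=0$. Every class in $H^1(M)$ has a balanced representative, obtained by replacing $\alpha$ with $\alpha-\frac13p^*p_*\alpha$.

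Let $x=(x_1,x_2,x_3,x_4)$ be classes in $H^1(M)$ with $x_i\cup x_j=0$ for all $i,j$. Choose balanced representatives $\alpha_i$, and forms $\theta_{kl}$ with $d\theta_{kl}=\alpha_k\alpha_l$. Define
\begin{align}
\nu_p(x)&=\sum\Big[\lk_{S^3}\big(p_*(\alpha_1\alpha_j),p_*(\alpha_k\alpha_l)\big)-2\lk_M(\alpha_1\alpha_j,\alpha_k\alpha_l)\Big]\label{nu1}\\
&=\int_{S^3}\sum\Big[p_*(\alpha_1\alpha_j)\,p_*\theta_{kl}-2p_*(\alpha_1\alpha_j\theta_{kl})\Big].\label{nu2}
\end{align}
Here and below, $\sum$ runs over the three cyclic permutations $(j,k,l)$ of $(2,3,4)$.

\begin{lem}
The number $\nu_p(x)$ is independent of the choices. It is multilinear and alternating in the $x_i$.
\end{lem}
\begin{proof}
Expression \eqref{nu1} is multilinear and alternating in the $\alpha_i$, because $\lk$ is symmetric. So it suffices to replace $\alpha_1$ by another balanced form $\alpha_1+df$. The function $p_*f$ is constant, and we may assume that it is zero. The change in \eqref{nu1} is
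\begin{equation}\label{change}
\int_{S^3}\Big[\sum p_*(f\alpha_j)\,p_*(\alpha_k\alpha_l)-6\,p_*(f\alpha_2\alpha_3\alpha_4)\Big].
\end{equation}
For a vector in $\R^3$ let $\langle\,\cdot\,\rangle$ denote the sum of its coordinates, and multiply vectors coordinatewise. If $\langle u\rangle=0$ then $\langle u^2\rangle^2=2\langle u^4\rangle$. Polarizing, for vectors with coordinate sum zero,
$$\langle uv\rangle\langle wz\rangle+\langle uw\rangle\langle vz\rangle+\langle uz\rangle\langle vw\rangle=6\langle uvwz\rangle .$$
Apply this to the values of $f,\alpha_2,\alpha_3,\alpha_4$ on the three sheets, and antisymmetrize in the tangent vectors. The result is that the integrand of \eqref{change} vanishes.
\end{proof}

Suppose now that $p'$ is obtained from $p$ by a local move in a ball $B$. Put $X=p^{-1}(B)$, and let $Y$ be the closure of $M\setminus X$. We regard $p'$ as a map $M\to S^3$ that agrees with $p$ on $Y$.

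\begin{lem}\label{invariance}
We have $\nu_{p'}(x)=\nu_p(x)$ in each of the following cases:
\begin{itemize}
\item[(a)] the restrictions of $x_1,\dots,x_4$ to $X$ are linearly dependent;
\item[(b)] $X$ is disconnected.
\end{itemize}
\end{lem}
\begin{proof}
In both cases we choose $p$-balanced forms $\alpha_i$ and $p'$-balanced forms $\alpha_i'=\alpha_i+df_i$, with $f_i=0$ on $Y$. We can then take
$$\theta_{kl}'=\theta_{kl}+f_k\alpha_l'-f_l\alpha_k ,$$
so that the two integrands in \eqref{nu2} agree outside $B$. It will remain to see that both vanish over $B$.

(a) After a linear change of the $x_i$ we may assume that $x_1|_X=0$. Choose $\alpha_1$ to vanish on $X$; balancing preserves this property. Each $p'_*\alpha_i$ is closed and vanishes outside $B$, so it is the differential of a function that vanishes outside $B$. Hence $\alpha_i'=\alpha_i-\frac13p'^*p'_*\alpha_i$ has the required form. Moreover $\alpha_1'=\alpha_1$ vanishes on $X$, so both integrands vanish over $B$.

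(b) If the tangle in $B$ is empty, then (a) applies. Otherwise $X$ is the union of a ball $X_1$ and a component $X_0$ that doubly covers $B$ under both $p$ and $p'$. The two involutions $\tau,\tau'$ of $X_0$ agree on $\partial X_0$.

A closed $\tau$-invariant $1$-form comes from $B$ and is therefore exact. So we can choose $\alpha_i$ to vanish on $X_1$ and to satisfy $\tau^*\alpha_i=-\alpha_i$ on $X_0$. Balancing does not alter it on $X$. Let $\alpha_i'$ equal $\frac12(\alpha_i-\tau'^*\alpha_i)$ on $X_0$, and $\alpha_i$ elsewhere. On $X_0$ the difference $\alpha_i'-\alpha_i$ comes from a closed form on $B$ that vanishes on $\partial B$. Thus it equals $df_i$, with $f_i$ supported in $X_0$.

Choose $\theta_{kl}$ to vanish on $X_1$. The form $\alpha_1\alpha_j$ is $\tau$-invariant on $X_0$ and zero on $X_1$. Hence $p_*(\alpha_1\alpha_j)\,p_*\theta_{kl}=2p_*(\alpha_1\alpha_j\theta_{kl})$ over $B$. The same argument applies to $p'$.
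\end{proof}

\begin{lem}\label{jump}
Suppose that over $B=D\times I$ the map $p$ is the product of the covering $q:S=\Sigma(\rho_2)\to D$ with $I$. Suppose also that the $x_i$ restrict to a basis of $H^1(S)$. If $p_n$ is obtained by inserting $W^n$ in $B$, then $\nu_{p_n}(x)=\nu_p(x)+n\mu_0$ for a constant $\mu_0\neq0$.
\end{lem}
\begin{proof}
We use $D'$ and $S'$ from the proof of Lemma~\ref{local}. The braid $W^n$ is traced by an isotopy $h_t$ of $D$, fixed on $\partial D$, that turns $D'$ through $3n-2n=n$ full turns. The lift $\tilde h_1$ of $h_1$ consists of cancelling twists in the annulus $S\setminus S'$. So there is an isotopy $g_t$ from the identity to $\tilde h_1$ that is fixed on $S'\cup\partial S$. On $S\times I$ we may take
$$p_n(y,t)=(h_tqg_t^{-1}(y),t).$$
On $S'\times I$ this is $p$ followed by $n$ full twists of the cylinder $D'\times I$.

We have $H^1(S)\cong H^1(S',\partial S')$, and the involution of $S'$ over $D'$ acts on this space by $-1$. Choose balanced forms $\alpha_i$ whose restrictions to $S\times I$ are pulled back from anti-invariant forms supported in $S'$. They are balanced for $p_n$ too, and the terms $\lk_M$ in \eqref{nu1} do not change.

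Over $B$ the form $p_*(\alpha_i\alpha_j)$ is the pullback of a $2$-form supported in $D'$, with integral $m_{ij}=\int_S\alpha_i\alpha_j$. For $p_n$ it is replaced by its image under the $n$ twists. This changes the linking number of two such forms by $\pm n$ times the product of their integrals. Indeed, by Stokes' theorem the change is unaffected if either $2$-form on $D'$ is altered by the differential of a form supported in $D'$. So the two forms may be concentrated near distinct points, and the assertion becomes the usual one for two parallel strands.

Thus $\mu_0=\pm\sum m_{1j}m_{kl}$. This is the Pfaffian of the intersection form of $S$ in the basis $x_i|_S$, so it is not zero.
\end{proof}

\subsection{Fewer than six strands}

\begin{thm}\label{six}
No finite set of local moves on at most five strands is complete in degree $3$. More precisely, for each such set there is a manifold whose tricolored links fall into infinitely many classes under these moves.
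\end{thm}
\begin{proof}
Let $m$ bound the first Betti numbers of the total spaces of the tangles in the given moves.

\medskip\noindent{\bf Step 1: the manifold.}
Choose $n\geq8$ with $n-2>m$. On the lattice of antisymmetric integer $n\times n$ matrices, $\mu(x,y,z)=\operatorname{tr}(xyz)$ is an alternating trilinear form. Sullivan \cite{S1} proved that every integral alternating trilinear form on a lattice is the triple cup product form on $H^1(M;\Z)$ of some closed oriented $3$-manifold. Let $M$ realize $\mu$.

The rank of the bilinear form $\mu(x,\cdot,\cdot)$ is the rank of $y\mapsto[x,y]$. Put a real matrix $x\neq0$ in block diagonal form, with a non-zero first $2\times2$ block. The entries joining that block to any other block contribute at least $2$ to the rank. Hence
\begin{equation}\label{rank}
\operatorname{rank}\mu(x,\cdot,\cdot)\geq n-2>m\qquad\text{for all }x\neq0\text{ in }H^1(M).
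\end{equation}
If $x$ is dual to an embedded surface, then $\mu(x,\cdot,\cdot)$ factors through the first cohomology of that surface. So every embedded sphere or torus in $M$ is null-homologous. The Thurston seminorm is therefore a norm \cite{T}, and the homeomorphisms of $M$ act on $H^1(M;\Z)$ through a finite group.

Let $x_i=e_{2i-1,2i}-e_{2i,2i-1}$ for $i=1,\dots,4$, where the $e_{ij}$ are the matrix units. These matrices commute, so $x_i\cup x_j=0$ by Poincar\'e duality. Let $\mathcal O$ be the finite orbit of $x=(x_1,\dots,x_4)$ under homeomorphisms. For a tricolored link $L$ representing $M$, with covering $p:M\to S^3$, put
$$\|L\|=\max_{x'\in\mathcal O}|\nu_p(x')| .$$
This does not depend on the identification of $E(L)$ with $M$.

\medskip\noindent{\bf Step 2: the given moves preserve $\|L\|$.}
Consider one application of a move, with $X$ and $Y$ as above. By Lemma~\ref{invariance}(b) we may assume that $X$ is connected.

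We claim that $Y$ is connected. If not, $Y$ consists of balls and at most one double covering $Y_0$ of a ball. Since $b_1(M)>m$, some class $y\neq0$ vanishes on $X$. It comes from $H^1(Y,\partial Y)$, so $Y_0$ exists and $y$ comes from $H^1(Y_0,\partial Y_0)$. The involution of $Y_0$ acts by $-1$ on $H^1(Y_0,\partial Y_0)$ and on $H^1(Y_0)$, and it preserves the orientation. Hence $\mu(y,\cdot,\cdot)=0$, contrary to \eqref{rank}.

Next, $\partial X$ is connected. Otherwise one of its components is a sphere mapping homeomorphically to $\partial B$. This sphere is non-separating because $X$ and $Y$ are connected, which contradicts Step 1.

So $\partial X$ is a connected $3$-sheeted covering of $S^2$ with at most ten branch values, and its genus is at most $3$. The image of $H^1(M)$ in $H^1(\partial X)$ is isotropic, so it has dimension at most $3$. Given $x'\in\mathcal O$, some non-trivial linear combination $y$ of its four classes therefore vanishes on $\partial X$.

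Then $y|_X$ comes from $H^1(X,\partial X)$. Extending by zero gives a class $y'\in H^1(M)$ with $y'|_X=y|_X$, for which $\mu(y',\cdot,\cdot)$ factors through $H^1(X)$. By \eqref{rank}, $y'=0$. Thus $y|_X=0$, and Lemma~\ref{invariance}(a) shows that $\nu_p(x')$ is unchanged.

\medskip\noindent{\bf Step 3: $\|L\|$ is unbounded.}
Represent $M$ by the closure of $\overline{T_1}T_2$ as in Subsection~\ref{moves}, with middle word $\rho$ of length $2g+2$. The classes $x_i$ restrict to independent classes on $\Sigma(\rho)$, and these span an isotropic rational subspace. So $H_1(\Sigma(\rho);\Z)$ has a symplectic basis $u_1,v_1,\dots,u_g,v_g$ such that the duals of $u_1,\dots,u_4$ span that subspace. The classes
$$u_1,\qquad v_1+u_2,\qquad u_3,\qquad v_3+u_4$$
form a symplectic basis of a sublattice $\Lambda$ of rank $4$. The $x_i$ restrict to a basis of $\operatorname{Hom}(\Lambda,\R)$.

Every symplectic isomorphism of homology is induced by a homeomorphism. By Corollary~\ref{lifting}, there is then a braid $\B$ from $\rho$ to $\rho_g$ whose lift takes $\Lambda$ to the homology of the genus $2$ surface over the first six branch values. The closures $L_s$ of $\overline{T_1}\B W^s\B^{-1}T_2$ all represent $M$. By Lemma~\ref{jump}, $\|L_s\|\to\infty$ as $s\to\infty$.
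\end{proof}

\subsection{The $2$-sheeted case}\label{twosheets}

\begin{thm}\label{two}
No finite set of local moves is complete in degree $2$.
\end{thm}
\begin{proof}
Let $m$ bound $\dim H_1(X,\partial X;\Z/2)$ for the total spaces $X$ of the tangles in a given finite set of moves. Choose an odd number $n\geq5$ with $n>m+3$. Let $L_1$ be the union of $n$ fibers of the Hopf fibration, and let $M$ be its double covering.

Any other Hopf fiber has odd linking number with $L_1$, so its preimage is connected. Hence $M$ is Seifert fibered over a sphere with $n$ cone points of order $2$, and the covering involution rotates each regular fiber by half a turn. The center of $\pi_1(M)$ is infinite cyclic, generated by the fiber. The quotient $\Gamma$ by the center is a cocompact Fuchsian group, with $H_1(\Gamma;\Z/2)\cong(\Z/2)^{n-1}$.

Like every oriented Seifert manifold over a sphere, $M$ is also the double covering of a Montesinos link $L_2$, with an involution that reverses the fibers \cite[Chapter 12]{BZ}. So the involutions of $L_1$ and $L_2$ act on the center with opposite signs. We show that the given moves cannot change this sign.

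Suppose that one does. We then have two involutions of $M$, with opposite signs, that agree on the closure $Y$ of $M\setminus X$. Their product $\phi$ is the identity on $Y$ and inverts the center. Since $\phi$ preserves the orientation of $M$, it induces an orientation reversing automorphism of $\Gamma$. The associated homeomorphism of the circle at infinity has exactly two fixed points.

An element of $\Gamma$ fixed by the automorphism commutes with this homeomorphism, so it preserves the set of those two points. The fixed subgroup thus stabilizes a geodesic, and each of its subgroups is generated by at most two elements. If $Y$ is connected, this applies to the image of $\pi_1(Y)$. If not, $Y$ consists of two balls. In either case the image of $H_1(Y;\Z/2)$ in $H_1(\Gamma;\Z/2)$ has dimension at most $2$. The exact sequence of $(M,Y)$ and excision now give $n-1\leq m+2$, a contradiction.
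\end{proof}

\section{Some Open Questions}\label{questions}

\begin{itemize}
\item[{\bf 1.}] The manifold in Theorem~\ref{six} depends on the given moves and has large first Betti number. Are six strands needed for each individual manifold? In particular, does some finite set of moves on fewer strands relate all $3$-sheeted coverings $S^3\to S^3$?
\item[{\bf 2.}] Can the tricolored links representing a given manifold be classified modulo $\MM$? How much of the answer is detected by colorings with Moufang loops?
\item[{\bf 3.}] Is there a finite local calculus in degree $3$ for coverings of $B^4$ branched over ribbon surfaces, like the one given in \cite{BP1} for higher degrees?
\end{itemize}

\appendix

\section{Moufang loops}\label{loops}
A \emph{loop} is a set with a product and a unit, in which all left and right multiplications are bijections. It is a \emph{Moufang loop} if
$$(xy)(zx)=(x(yz))x$$
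for all $x,y,z$. In a Moufang loop any two elements generate a group, so expressions such as $xu^{-1}x$ need no brackets and inverses obey the usual rules. A loop is \emph{simple} if it has no proper non-trivial normal subloop. Equivalently, the group generated by its left and right multiplications acts primitively on it. See \cite{Br} for these facts. Paige \cite{Pa} constructed finite simple Moufang loops that are not associative; the smallest has $120$ elements.

\section{PL forms}\label{forms}
A \emph{PL form} on a compact polyhedron is a compatible family of real polynomial forms on the simplices of some triangulation, taken up to subdivision. The de Rham theorem and Stokes' theorem hold for these forms, and forms on a subpolyhedron extend to the whole polyhedron \cite{S2}.

Let $p:M\to S^3$ be a $3$-sheeted covering, made simplicial. The \emph{trace} $p_*\alpha$ of a form is defined on each simplex of $S^3$ as the sum of $\alpha$ over the simplices above it, counted with their local degrees. It commutes with $d$, and satisfies $p_*p^*=3$ and $\int_{S^3}p_*\alpha=\int_M\alpha$.

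For exact $2$-forms $\omega$ and $\omega'=d\theta'$ on a closed oriented $3$-manifold $N$, the \emph{linking number} is
$$\lk_N(\omega,\omega')=\int_N\omega\,\theta' .$$
By Stokes' theorem it is symmetric and independent of $\theta'$. For forms dual to disjoint null-homologous curves it is the ordinary linking number.

\end{document}
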